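# Large-data decay and scattering for the nonlinear Klein–Gordon equation on Schwarzschild manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the massive defocusing cubic Klein–Gordon equation outside a Schwarzschild black hole, for arbitrary data of finite energy. For radial solutions we prove that the wave operators exist and are asymptotically complete in the energy space. Without any symmetry, we prove that the local energy and the potential energy of every solution tend to zero, and that every linear solution is the asymptotic state of a nonlinear one. Moreover, every solution approaches a unique linear solution, in the energy norm outside a region $1\ll r\ll t$, and in the gradient norm on the whole space in the time mean.

## 1. Introduction

The exterior Schwarzschild manifold of mass $M>0$ is $\mathbb R\times(2M,\infty)\times S^2$ with the metric
$$g=F\,dt^2-F^{-1}dr^2-r^2d\omega^2,\qquad F=1-\frac{2M}{r}.$$
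We consider real or complex solutions of
$$\Box_gu+m^2u+\kappa|u|^2u=0,\qquad m>0,\ \kappa>0. \tag{1.1}$$
By scaling we take $M=\kappa=1$. The mass $m$ remains arbitrary.

Linear scattering on this manifold goes back to Dimock [Di] and Dimock and Kay [DK], and Bachelot [Ba] proved asymptotic completeness for the linear massive equation. Bachelot and Nicolas [BN], [Ni] solved the Cauchy problem for (1.1) and obtained radiation conditions at the horizon and, when $m=0$, at infinity. Łaba and Soffer [LS] singled out nonlinear scattering for such equations as an important open problem. They solved a model of it: a nonlinear Schrödinger equation with radial, localized data.

The massless equation has since been studied extensively; see [BSo], [BSt], [MMTT], [MWY]. That work, like the flat theory of [MS], [GV], rests on Morawetz estimates. For $m>0$ the field also feels an attractive Coulomb potential, which has stable bound orbits. Each angular mode of a linear solution then decays locally only like $t^{-5/6}$ [PSV]. Shlapentokh-Rothman and Van de Moortel [SV] proved polynomial decay for localized linear solutions. They also constructed exponentially accurate quasimodes and showed that the Morawetz estimate with a source is false. Small smooth solutions of the related Maxwell–Higgs system are the subject of the preprint [GMA]. We know of no earlier decay or scattering theorem for large solutions of (1.1), radial or not.

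We prove the following for finite-energy solutions of any size.

- *Radial solutions* (Theorem 7.2). Every solution converges in the energy norm to a linear solution, and this correspondence is a homeomorphism of the radial energy space.
- *Decay without symmetry* (Proposition 6.1). The local energy and the total potential energy of every solution tend to zero. In particular there is no nonzero periodic or quasiperiodic solution.
- *Scattering without symmetry* (Theorem 7.1). Every linear solution is the limit, in the energy norm, of a solution of (1.1). Every solution of (1.1) is the sum of a unique linear solution and a remainder. The energy of the remainder outside $R\le r\le\delta t$ tends to zero for all $R,\delta>0$, and its spatial gradient tends to zero in $L^2$ in the time mean.

For nonradial solutions we do not prove that the total energy of the remainder tends to zero. The one possibility left open is a cloud of rest mass that drifts out through ever larger stable orbits.

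The proofs use a dilation identity cut off along curves $r=\rho(t)$. Its errors are integrable on the free-fall curve $\rho=t^{2/3}$, and this gives spatial decay for the weak limits of a solution as $t\to\infty$. We show that these limits are static near the horizon and analytic in time, hence zero. This rigidity statement takes the place of the Morawetz estimate.

Several ideas are borrowed. Moving cutoffs and asymptotic observables come from $N$-body scattering [Gr], [De]. For the splitting into radiation and a weakly bound part see [Tao], [So]. Analyticity in time as a route to unique continuation is due to Hale and Raugel [HR] and Joly and Laurent [JL]; see also [LL]. The estimates at the horizon are versions of the red-shift estimate [DR] and of the Carleman estimates of [IK]. The subdivision of time in Section 5 follows [BC], [Ta].

Section 2 sets up the energy space, and Section 3 treats the separated linear equation. Sections 4 and 5 contain the a priori estimates. We prove decay in Section 6 and scattering in Section 7.

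## 2. Preliminaries

Let $x=r+2\log(r-2)-3$. Then $dr/dx=F$, the horizon is at $x=-\infty$, and the photon sphere $r=3$ is at $x=0$. The function $\psi=ru$ satisfies
$$P\psi+W|\psi|^2\psi=0,\qquad P=\partial_t^2+H,\qquad H=-\partial_x^2-W\Delta_{S^2}+V, \tag{2.1}$$
where $W=F/r^2$ and $V=F(m^2+2r^{-3})$. We have
$$W'=-2(r-3)r^{-2}W,\qquad V\ge cW,\qquad |V'|\le CW.$$
As $x\to+\infty$, $V=m^2-2m^2/x+O(x^{-2}\log x)$, and this expansion may be differentiated. As $x\to-\infty$, $W\approx V\approx e^{x/2}$, and there is an $x_1<0$ such that
$$W'\ge W/4,\quad V'\ge V/4\qquad\text{for }x\le x_1. \tag{2.2}$$

Integrals $\int$ and norms $\|\cdot\|_p$ refer to $dx\,d\omega$, and $\iint$ includes $dt$. An interval $J$ of values of $x$ stands for $J\times S^2$. Put
$$e_0[\psi]=\tfrac12\big(|\psi_t|^2+|\psi_x|^2+W|\nabla_\omega\psi|^2+V|\psi|^2\big),\qquad \sigma[\psi]=W\big(|\nabla_\omega\psi|^2+|\psi|^2\big).$$
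Let $\mathcal E$ be the completion of $C_c^\infty$ in the norm $\|H^{1/2}\psi\|_2$. The energy space is $\mathcal H=\mathcal E\times L^2$, with its real inner product. We write $\|\psi(t)\|_{\mathcal H}^2=2\int e_0[\psi]$ for the squared norm of $(\psi,\psi_t)$. By Hardy's inequality, $\|\langle x\rangle^{-1}\psi\|_2\le C\|\psi\|_{\mathcal E}$.

**Lemma 2.1.** *Let $\|\psi\|_{\mathcal E}\le1$ and let $J$ be an interval.*

*(i) $\int W|\psi|^4\le C$ and $\int_JW^2|\psi|^6\le C\int_J\sigma$.*

*(ii) $\int_JW|\psi|^4\le C\int_J\sigma$ if $J\subset[x_1,\infty)$.*

*(iii) If $\beta=(1+\rho^2e^{x/8})^{-1}$ with $\rho\ge1$, then $\|\beta W\psi^3\|_2\le C\rho^{-2}+C\int\beta\sigma$.*

*Proof.* We may take $\psi\in C_c^\infty$. Let $n(x)=\int_{S^2}|\psi|^4$. The Gagliardo–Nirenberg inequalities on $S^2$ read
$$\int_{S^2}|\psi|^6\le Cn\,\|\psi\|^2_{H^1(S^2)},\qquad n\le C\|\psi\|^2_{L^2(S^2)}\|\psi\|^2_{H^1(S^2)}.$$
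The second gives (ii). The first gives $\int_JW^2|\psi|^6\le C\sup(Wn)\int_J\sigma$.

Since $xW'\le0$, integrating $(Wn)'$ from $0$ and using the trace theorem yields $\sup Wn\le C+4\|W\psi^3\|_2$. Hence $\sup Wn\le C$. Integrating $(Wn)'$ over $x\le x_1$ and using (2.2) completes (i).

For (iii), let $j=\|\beta W\psi^3\|_{L^2(x\le x_1)}$. The function $\beta W$ increases on $x\le x_1$, so $\beta Wn\le C\rho^{-2}+4j$ there. Thus $j^2\le C(\rho^{-2}+j)\int\beta\sigma$. For $x\ge x_1$ we have $\beta\le C\rho^{-2}$. $\Box$

By (i), the nonlinearity is locally Lipschitz from $\mathcal E$ to $L^2$. Therefore (2.1) is globally well posed in $\mathcal H$, has finite speed of propagation, and conserves
$$E(\psi)=\tfrac12\|\psi\|^2_{\mathcal H}+\tfrac14\int W|\psi|^4$$
(cf. [Ni]). By Rellich's theorem and uniqueness, the flow is weakly sequentially continuous.

A *solution* will mean a finite-energy solution of (2.1), and a *linear solution* a finite-energy solution of $P\phi=0$. Constants may depend on $m$ and on an upper bound for the energy. The letter $\theta$ denotes small positive exponents which may change from line to line.

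If $P\psi=f$ and $b(t,x)$ is a real weight, decaying in $t$ in the second formula, then
$$\frac d{dt}\int b\,e_0=\int\big(b_te_0-b_x\operatorname{Re}\bar\psi_t\psi_x+b\operatorname{Re}\bar f\psi_t\big), \tag{2.3}$$
$$\iint b|\psi_t|^2=\iint b\big(|\psi_x|^2+W|\nabla_\omega\psi|^2+V|\psi|^2-\operatorname{Re}\bar f\psi\big)+\tfrac12\iint(b_{tt}-b_{xx})|\psi|^2. \tag{2.4}$$
These and the similar identities below hold at energy regularity by approximation, since $f\in L^1_{loc}L^2$.

## 3. The one-dimensional linear problem

On spherical harmonics of degree $\ell$, $H$ becomes $H_\ell=-\partial_x^2+\ell(\ell+1)W+V$. We use the standard eigenfunction expansion for such step-like potentials. The spectrum is absolutely continuous. The generalized eigenfunctions with eigenvalue $\lambda^2$ are $\varphi_-(x,\lambda)$, $\lambda>0$, incident from the horizon, and $\varphi_+(x,\lambda)$, $\lambda>m$, incident from infinity. They are normalized so that the spectral measure is $d\lambda$.

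As $x\to-\infty$, $\sqrt{2\pi}\,\varphi_\pm$ is asymptotic to a combination of $e^{\pm i\lambda x}$ with coefficients of modulus at most 1. As $x\to+\infty$, it decays exponentially if $\lambda<m$. If $\lambda>m$, it is a combination of $e^{\pm ix\sqrt{\lambda^2-m^2}}$ with bounded WKB amplitudes. Locally uniformly in $\lambda\ne0,m$, the $j$-th $\lambda$-derivatives of the amplitudes are $O(\log^j(2+|x|))$.

Let $\mathcal D$ be the span of the linear solutions of fixed $\ell$ whose expansion coefficients are in $C_c^\infty((0,\infty)\setminus\{m\})$. It is dense in $\mathcal H$. Each $\phi\in\mathcal D$ is bounded together with its derivatives. Integration by parts in $\lambda$ and van der Corput's lemma give a $c_0>0$ such that, as $t\to\infty$,
$$|\phi|+|\partial\phi|=O(t^{-2})\ \text{ for }|x|\le c_0t,\qquad |\phi|+|\partial\phi|=O(x^{-1/4})\ \text{ for }x\ge c_0t. \tag{3.1}$$
By density, the local energy and $\int W|\phi|^4$ tend to zero for every linear solution.

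If $-\varphi''-q\varphi=g$ with $q$ real, and $a(x)$ is real, set
$$G_a=a\big(|\varphi'|^2+q|\varphi|^2\big)-a'\operatorname{Re}\bar\varphi\varphi'+\tfrac12a''|\varphi|^2.$$
Then
$$G_a'=\big(2a'q+aq'+\tfrac12a'''\big)|\varphi|^2-\operatorname{Re}\bar g\,(2a\varphi'-a'\varphi). \tag{3.2}$$

**Lemma 3.1.** *Radial linear solutions satisfy $\int_{\mathbb R}\|W^{2/5}\phi(t)\|_\infty^2dt\le C\|\phi\|^2_{\mathcal H}$.*

*Proof.* By Plancherel's theorem and the embedding $H^1(\mathbb R)\subset L^\infty$, it suffices to show that $\|W^{2/5}\varphi\|_{H^1}\le C\lambda$ for $\varphi=\varphi_\pm(\cdot,\lambda)$ and $\ell=0$. Multiplying the equation by $W^{4/5}\bar\varphi$ reduces this to
$$\|W^{2/5}\varphi\|_2\le C\min(\lambda,1).$$

For small $\lambda$, $\varphi$ is a constant multiple of $\lambda\varphi_2/\operatorname{Wr}(\varphi_1,\varphi_2)$. Here $\varphi_1\sim e^{-i\lambda x}$ at $-\infty$, while $\varphi_2$ decays exponentially at $+\infty$ and is $O(\langle x\rangle)$. The Wronskian does not vanish at $\lambda=0$, because $V>0$. This settles an interval $0<\lambda\le\lambda_0$.

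Let $\lambda\ge\lambda_0$ and $q=\lambda^2-V$, and fix a large $x_*$. Gronwall's inequality gives $|\varphi|+|\varphi'|/\lambda\le C$ for $x\le x_*$.

If $\lambda<m$, take $a=x^{2/5}$. Since $q\le(2m^2+o(1))/x$ and $xV'=(2m^2+o(1))/x$, for $x\ge x_*$ we have
$$G_a'=x^{-3/5}\big(\tfrac45q-xV'+O(x^{-2})\big)|\varphi|^2\le-cx^{-8/5}|\varphi|^2.$$
As $G_a(\infty)=0$, this gives $\int_{x_*}^\infty x^{-8/5}|\varphi|^2dx\le C$.

If $\lambda>m$, then $q\ge c\lambda^2/x$ and $|q^{(j)}|\le C_jqx^{-j}$ for $x\ge x_*$. Take $a=q^{-1/2}$. Then $G_a\approx a(|\varphi'|^2+q|\varphi|^2)$ and $|G_a'|\le Cx^{-2}G_a$. Hence $G_a\le C\lambda$ and $|\varphi|^2\le Cx^{1/2}$, which suffices. $\Box$

The next lemma is the familiar logarithmic estimate at a barrier top (cf. [BZ], [MMTT]).

**Lemma 3.2.** *If $\varphi\in H^2(\mathbb R)$ is supported in a compact interval $J$, then for all $\lambda\in\mathbb R$ and all $\ell$,*
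$$\|\varphi'\|_2+(1+|\lambda|+\ell)\|\varphi\|_2\le C_J\log\big(2+\min(|\lambda|,\ell)\big)\,\|(H_\ell-\lambda^2)\varphi\|_2.$$

*Proof.* Assume $J\supset[-1,1]$ and let $L^2=\ell(\ell+1)$. Gronwall's inequality handles bounded $|\lambda|+L$. For large $|\lambda|+L$ the term $V\varphi$ can be absorbed, so we omit it. Then
$$q=\mu+L^2(W(0)-W),\qquad\mu=\lambda^2-L^2W(0),$$
and $W(0)-W\approx-xW'\approx x^2$ on $J$.

Multiplying the equation by $2x\bar\varphi'+\bar\varphi$ and by $\bar\varphi$ gives
$$\|\varphi'\|_2^2+L^2\|x\varphi\|_2^2+|\mu|\|\varphi\|_2^2\le C\|g\|_2^2.$$
This suffices unless $|\mu|\le cL^2$ with $c$ small. In that case $|\lambda|\approx L$. Put $\delta^2=C_0(L+|\mu|)/L^2<1$ with $C_0$ large, and $\Gamma=\|g\|_2^2L^{-1}\log L$.

For $|x|\ge\delta$ we have $q\approx L^2x^2$. With $a=q^{-1/2}$ we get $G_a\approx a(|\varphi'|^2+q|\varphi|^2)$ and
$$|G_a'|\le CL^{-2}|x|^{-5}G_a+C|g|a^{1/2}G_a^{1/2}.$$
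Integrating from the ends of $J$ gives $G_a\le C\Gamma$. Thus $L\int_{|x|\ge\delta}|\varphi|^2\le C\Gamma\log L$.

On $[-\delta,\delta]$ we use the two multipliers again, estimating the boundary terms by $G_a(\pm\delta)$. Let $K=\int_{-\delta}^\delta(|\varphi'|^2+L^2x^2|\varphi|^2)$. Since $L\int_{-\delta}^\delta|\varphi|^2\le CK$, we obtain
$$K\le CL\delta^2\big(\Gamma+\|g\|_2\|\varphi\|_2\big),\qquad(L+|\mu|)\int_{-\delta}^\delta|\varphi|^2\le C\big(K+\Gamma+\|g\|_2\|\varphi\|_2\big).$$
Hence $L\|\varphi\|_2^2\le C\Gamma\log L+C\|g\|_2\|\varphi\|_2$, as required. $\Box$

## 4. The dilation identity

Let $P\psi=f$, let $a(t,x)$ be real, and put $A=a\partial_x+\frac12a_x$. Integration by parts gives
$$\begin{aligned}-\frac d{dt}\operatorname{Re}\int\bar\psi_tA\psi={}&\int\Big(a_x|\psi_x|^2-\frac a2\big(W'|\nabla_\omega\psi|^2+V'|\psi|^2\big)-\frac14a_{xxx}|\psi|^2\Big)\\&-\operatorname{Re}\int\Big(\bar\psi_t\big(a_t\psi_x+\tfrac12a_{xt}\psi\big)+\bar fA\psi\Big).\end{aligned} \tag{4.1}$$
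For $f=-W|\psi|^2\psi$, the term $-\operatorname{Re}\int\bar fA\psi$ equals $\frac14\int(a_xW-aW')|\psi|^4$.

Fix a large $R_0$. Fix a smooth $\chi$ with $\chi=0$ on $(-\infty,1]$, $\chi=1$ on $[2,\infty)$ and $\chi'>0$ on $(1,2)$. Call a Lipschitz function $\rho(t)$ *admissible* if $\rho\ge R_0$ and $|\dot\rho|\le\rho/32$. For such $\rho$ set
$$a=\chi(x/\rho),\qquad\beta=(1+\rho^2e^{x/8})^{-1},\qquad\gamma_\rho=\rho^{-2}+\dot\rho^2/\rho,$$
$$\mathcal G_\rho=\operatorname{Re}\int\bar\psi_t(\beta\psi_x-A\psi),$$
$$D_\rho[\psi]=\int\Big(a_x|\psi_x|^2+\frac ax\sigma+|\beta_x|\big(|\psi_t|^2+|\psi_x|^2\big)+\beta\sigma\Big)+\gamma_\rho\|\psi\|^2_{\mathcal H}.$$
Thus $\mathcal G_\rho$ measures the momentum directed towards the two ends. It is bounded by $CE$.

**Proposition 4.1.** *For every solution and every admissible $\rho$,*
$$\frac d{dt}\mathcal G_\rho\ge c\Big(D_\rho[\psi]+\int\beta W|\psi|^4\Big)-CE\gamma_\rho. \tag{4.2}$$
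*There is also a function $\epsilon(t)\to0$, depending on $\psi$ but not on $\rho$, such that if $t_1<t_2$ are large and $\rho(t_i)\le t_i$, then*
$$\int_{t_1}^{t_2}\Big(D_\rho[\psi]+\int\beta W|\psi|^4\Big)dt\le\epsilon(t_1)+C\int_{t_1}^{t_2}\gamma_\rho\,dt+C\sum_{i=1,2}\Big(\rho(t_i)^{-1/2}+\frac{\rho(t_i)}{t_i}\Big). \tag{4.3}$$
*The same holds for linear solutions, without the quartic terms.*

*Proof.* On the support of $a$ we have $-W'\ge cW/x$, so the angular and quartic terms in (4.1) have the right sign. The terms containing $V'$, $a_{xxx}$ and $a_{xt}$ are $O(E\gamma_\rho)$. Since $|a_t|\le2|\dot\rho|a_x$, the term containing $a_t$ is at most $\frac12\int a_x|\psi_x|^2+CE\gamma_\rho$.

Next,
$$\begin{aligned}\frac d{dt}\operatorname{Re}\int\beta\bar\psi_t\psi_x=\int\Big(&\beta_t\operatorname{Re}\bar\psi_t\psi_x-\tfrac12\beta_x\big(|\psi_t|^2+|\psi_x|^2\big)\\&+\tfrac12(\beta W)_x\big(|\nabla_\omega\psi|^2+\tfrac12|\psi|^4\big)+\tfrac12(\beta V)_x|\psi|^2\Big).\end{aligned}$$
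Here $0\le-\beta_x\le\beta/8$ and $|\beta_t|\le|\beta_x|/2$. We use (2.2) for $x\le x_1$, and $\beta\le C\rho^{-2}$ for $x\ge x_1$. This proves (4.2).

For $\rho=t^{2/3}$ the error $\gamma_\rho$ is integrable, so $\mathcal G_\rho$ has a limit $\mathcal G_\infty$ along this curve. Given $R_0\le R\le t$, we join the point $(t,R)$ to the curve at the times $t/2$ and $2t$.

- If $R\le t^{2/3}$, take $\rho(s)=\min\{s,\,R^{3/2}+2|s-t|\}^{2/3}$. Then $\int\gamma_\rho\,ds\le CR^{-1/2}$.
- If $R\ge t^{2/3}$, let $\sqrt\rho$ be affine on $[t/2,t]$ and on $[t,2t]$. Then $\int\gamma_\rho\,ds\le CR/t$.

Applying (4.2) on both intervals gives
$$|\mathcal G_R(t)-\mathcal G_\infty|\le o(1)+C(R^{-1/2}+R/t),$$
uniformly in $R$. Now integrate (4.2) over $[t_1,t_2]$. $\Box$

Define $\alpha(t,R)>0$ by
$$\alpha(t,R)^2=R^{-2}+R^{-1}\int_t^{t+R}\!\!\int_{[R,20R]}\sigma[\psi]\,ds.$$
Apply (4.3) with $\rho=R/2$ if $R\le t^{2/3}$, and with $\rho=s^{2/3}/4$ otherwise. We obtain
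$$\alpha(t,R)\to0\qquad\text{as }\min(t,R)\to\infty. \tag{4.4}$$

A solution $v$ is a *limit solution* of $\psi$ if $\psi(t_n)\rightharpoonup v(0)$ in $\mathcal H$ for some $t_n\to\infty$. Then $\psi(t_n+t)\rightharpoonup v(t)$ for all $t$.

**Corollary 4.2.** *A limit solution satisfies, for all $t\in\mathbb R$, $R\ge1$ and $h\ge0$,*
$$\int_t^{t+R}\!\!\int_{[R,2R]}\big(|v_x|^2+\sigma[v]\big)ds\le CR^{1/2},\qquad\int_{x\le-h}e_0[v](t)\le Ce^{-h/32}. \tag{4.5}$$

*Proof.* Take $\rho$ constant in (4.3) and pass to the weak limit. The integral of $D_\rho[v]+\int\beta W|v|^4$ over any time interval of length $\rho$ is then at most $C\rho^{-1/2}$. Finitely many values $\rho\approx R$ give the first bound.

With $\rho=e^{h/16}$, the energy in $|x+h|\le2$, averaged over a unit time interval, is at most $Ce^{-h/32}$. Finite speed of propagation gives the same bound in $|x+h|\le1$ at each time. Now sum over $h$. $\Box$

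## 5. Space-time estimates

Norms of a function written as $\phi/r$ are Euclidean norms in the variable $r\omega\in\mathbb R^3$.

**Lemma 5.1.** *There is a neighbourhood $\mathcal N$ of $(3,6)$ with the following property. Let $R,K\ge1$, and let $P\phi=f$ on a time interval $I$ with $|I|\le KR$. Suppose that $\phi$ is supported in $\{x\ge x_0,\ R/K\le r\le KR\}$. Put $B=\sup_I\|\phi\|_{\mathcal H}+\|f\|_{L^1L^2}$. Then, for $(q,p)\in\mathcal N$,*
$$\|\phi/r\|_{L^qW^{1/8,p}}\le CB,\qquad\|\phi/r\|_{L^3L^6}\le C\|\phi/r\|_{L^\infty L^4}^\theta B^{1-\theta}. \tag{5.1}$$
*The constants are independent of $R$ and are at most $C_Ke^{C|x_0|}$.*

*Proof.* We use the flat Strichartz estimates ([GV], [MNO]). Let $q>2$, $2\le p<\infty$, $d=\frac12-\frac1p$ and $\frac1q\le\frac32d$, and put $s=\max(d+\frac1q,\,3d-\frac1q)$. Then
$$\|u\|_{L^qW^{1-s,p}}\le C\big(\|(u,u_t)(0)\|_{H^1\times L^2}+\|(\partial_t^2-\Delta+m^2)u\|_{L^1L^2}\big). \tag{5.2}$$

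The function $u=\phi/r$ solves $u_{tt}-\partial_i(g^{ij}\partial_ju)+m^2u=\tilde f$. Here $\|\tilde f\|_{L^1L^2}\le CB$, because the lower order coefficients moved into $\tilde f$ are $O(1/R)$. The matrix $g^{ij}$ extends to a uniformly elliptic matrix on $\mathbb R^3$ with $|\nabla g^{ij}|\le CR^{-2}$. By Duhamel's formula it is enough to treat solutions of the extended equation with $\tilde f=0$ and energy 1.

Let $u_N$, $N=1,2,4,\dots$, be the Littlewood–Paley pieces of $u$. By the usual commutator estimate,
$$\|(\partial_t^2-g^{ij}\partial_i\partial_j+m^2)u_N\|_{L^2}\le CR^{-2}.$$
Put $\tau=RN^{-1/2}$, and take a partition of unity $\zeta_k$ on cubes of side $\tau$. Freeze $g^{ij}$ at the centre of each cube. Then the functions $\zeta_ku_N$ solve constant coefficient equations whose sources have $\ell^2_kL^2$ norm at most $C(\tau R^{-2}N+\tau^{-1})\le C/\tau$.

On a time interval of length $\tau$, (5.2) therefore gives $\sum_k\|\zeta_ku_N\|^2_{L^qW^{1-s,p}}\le C$. For $N\ge2$,
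$$\|u_N\|_{L^p}\le CN^{s-1}\sup_h|h|^{s-1}\|u_N(\cdot+h)-u_N\|_{L^p}\le CN^{s-1}\Big(\sum_k\|\zeta_ku_N\|^2_{W^{1-s,p}}\Big)^{1/2},$$
because the supports have bounded overlap. For $N=1$ the resulting inequality is immediate. Summing over $O(N^{1/2})$ time intervals gives
$$\|u_N\|_{L^q(I;L^p)}\le CN^{s-1+1/(2q)}.$$
At $(q,p)=(3,6)$ the exponent is $-1/6$, so it is less than $-1/8$ nearby. This proves the first estimate, and the second follows by interpolation. At each step the constants depend polynomially on $1/F(x_0)$. $\Box$

**Proposition 5.2.** *Let $\psi$ be a solution, $I=[t,t+R]$, and suppose that $\alpha=\alpha(t,R)$ is small enough in terms of the energy. Then $\psi$ agrees on $I\times[5R,16R]$ with a solution $\tilde\psi$ that satisfies, on $I$,*
$$\|\tilde\psi/r\|_{L^3L^6}+\|\tilde\psi/r\|_{L^\infty L^4}\le C\alpha^\theta,\qquad\|\tilde\psi/r\|_{L^qW^{1/8,p}}\le C\quad\text{for }(q,p)\in\mathcal N.$$

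*Proof.* Choose $I_1=[t_1,t_1+1]\subset I$ with $\int_{I_1}\int_{[R,20R]}\sigma\,dt\le2\alpha^2$. Let $\zeta$ be a cutoff supported in $[3R,18R]$ and equal to 1 on $[4R,17R]$. Let $\phi$ and $\tilde\psi$ be the linear and nonlinear solutions with the data of $\zeta\psi$ at $t_1$. On $I$ both are supported in $[2R,19R]$, and $\tilde\psi=\psi$ on $[5R,16R]$.

By Lemma 2.1(i), $\|P(\zeta\psi)\|_{L^1(I_1;L^2)}\le C\alpha$. With $\Lambda=(1-\Delta_{S^2})^{1/2}$, the energy inequality then gives $\|R^{-1}\Lambda\phi\|_{L^2(I_1;L^2)}\le C\alpha$.

Let $\phi^\epsilon(t)=\int k(s)\phi(t+\epsilon s)\,ds$, where $k\in C_c^\infty(0,1)$ has integral 1. The linear solution $\Phi=R^{-1}\Lambda\phi^\epsilon$ satisfies $\|\partial_t^j\Phi(t_1)\|_2\le C\epsilon^{-j-1/2}\alpha$. So its conserved energy obeys
$$\|\Phi\|_{\mathcal H}^2=\|\Phi_t\|_2^2-\operatorname{Re}\int\bar\Phi\,\Phi_{tt}\le C\epsilon^{-3}\alpha^2.$$
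On $I$ we thus have $\int\sigma[\phi^\epsilon]\le C\epsilon^{-3}\alpha^2$ and $\|\phi-\phi^\epsilon\|_2\le C\epsilon$. Take $\epsilon=\alpha^{1/2}$. Lemma 2.1(ii), and interpolation between $L^2$ and $L^6$, give $\|\phi/r\|_{L^\infty L^4}\le C\alpha^{1/8}$.

Apply Lemma 5.1 to $\phi$ and to $\tilde\psi-\phi$. On any subinterval containing $t_1$, the norm $S=\|\tilde\psi/r\|_{L^3L^6}$ satisfies $S\le C\alpha^\theta+CS^3$. By continuity $S\le C\alpha^\theta$ on $I$. The other bounds follow from the energy inequality and (5.1). $\Box$

## 6. Local decay

**Proposition 6.1.** *For every solution and every compact interval $J$,*
$$\int_Je_0[\psi](t)+\int W|\psi(t)|^4\to0\qquad\text{as }t\to\infty.$$

We deduce this from the following rigidity statement.

**Proposition 6.2.** *Every limit solution is zero. Equivalently, $\psi(t)\rightharpoonup0$ in $\mathcal H$ as $t\to\infty$.*

*Proof of Proposition 6.1, given Proposition 6.2.* Put $f=-W|\psi|^2\psi$. By compactness, $\psi(t)\to0$ in $L^4_{loc}$. By (5.1), $f\to0$ in $L^1([t,t+1];L^2_{loc})$.

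*Potential energy.* By (4.4) and Proposition 5.2, $\|\psi(t)/r\|_{L^4([R,2R])}\to0$ as $\min(t,R)\to\infty$. The squares of these norms have a bounded sum over dyadic $R$, so the far region contributes little. Near the horizon we use (4.3) on $[t,t+1]$ with a large constant $\rho$. Since $\int\beta W|\psi|^4$ is uniformly Lipschitz in $t$, it is small at each late time. Hence $\int W|\psi|^4\to0$.

*Local energy.* Let $J=[-R_1,R_1]$ with $R_1\ge1$, and let $t_0\to\infty$. Take $\rho=(R^{3/2}+|t-t_0|)^{2/3}$, with $R$ so large that $\varpi=(1-\beta)(1-a)\ge\frac12$ on $4J$. For dyadic $L$, let $\Pi_L$ be the projection onto $L\le\ell+1<2L$. The form $D_\rho$ is diagonal in $\ell$, so (4.3) gives
$$\sum_L\int_{|t-t_0|\le t_0/2}D_\rho[\Pi_L\psi]\,dt\le o(1)+CR^{-1/2}. \tag{6.1}$$

Write $z=\Pi_L\psi$ and $T=\max(K,L^\epsilon)$, with $K$ large and $\epsilon$ small. Suppose first that $T\le t_0/2$. The lower order terms will be bounded by
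$$\eta_L=T\sup_{|t-t_0|\le T}\|(1-\beta)^{1/2}z\|_{L^2(x\le2\rho)}+\int_{|t-t_0|\le T}\|(1-\beta)\Pi_Lf\|_{L^2(x\le2\rho)}\,dt.$$
For fixed $L$, $\eta_L\to0$ as $t_0\to\infty$.

To bound $\eta_L$ uniformly, split the domain at $x=-h$. For $x\le-h$ use $1-\beta\le\rho^2e^{x/8}$. On $[-h,2\rho]$, the energy bounds $\|z\|_2$ by $C\rho e^hL^{-1}$. There, (5.1) and the fractional Leibniz rule also bound $f$ in $L^1H^{1/8}$ on unit time intervals, so that $\|\Pi_Lf\|_{L^1L^2}\le C(\rho e^h)^CL^{-1/8}$. Take $h$ to be a small multiple of $\log L$, and then $\epsilon$ small. We find $\eta_L\le C_{R,K}L^{-\theta}$, and so $\sum_L\eta_L\to0$.

Let $\zeta(t)$ be a cutoff to $|t-t_0|\le T$, equal to 1 for $|t-t_0|\le T/2$. Let $b(x)=\int_0^x\langle s\rangle^{-5/4}ds$, a weight of the kind used in [LS]. Integrate (4.1) for $z$ with the multiplier $\zeta^2b\varpi$.

The terms containing $f$ or an undifferentiated $z$ are $O(\eta_L)$. The remaining terms with a derivative on $\varpi$ are bounded by $CD_\rho[z]$. The remaining term with a derivative on $\zeta$ is at most
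$$\tfrac12\int\zeta^2b'\varpi|z_x|^2+CT^{-2}\rho^{5/4}.$$
Finally, $-bW'\ge0$, and $-bW'\approx x^2$ on $4J$. Together with (2.4), this gives
$$\int\zeta^2\int_{3J}\big(|z_x|^2+x^2e_0[z]\big)dt\le C_JB_L,\qquad B_L=\int_{|t-t_0|\le T}D_\rho[z]\,dt+C_RT^{-1/6}+\eta_L. \tag{6.2}$$

Let $\zeta_1(x)$ be supported in $3J$ and equal to 1 on $2J$. By (6.2), $\iint|P(\zeta\zeta_1z)|^2\le CB_L$. By Lemma 3.2 and Plancherel's theorem, there is a time with $|t-t_0|\le T/2$ at which
$$\int_{2J}e_0[z]\le CB_L\,T^{-1}\log^2(2L)\le CB_L.$$
By (2.3) and (6.2), the energy localized by a cutoff between $J$ and $2J$ changes by at most $CB_L$ on this time interval. Hence $\int_Je_0[z](t_0)\le C_JB_L$.

Suppose next that $L^\epsilon>t_0/2$. We now take $\rho=t^{2/3}$ and fix a large $t_1$. Integrate (2.3) with the weight $1-\beta$ over $t_1\le t\le t_0$, $x\le R_1+t_0-t$. Estimating $\Pi_Lf$ as above, we get
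$$\int_Je_0[z](t_0)\le C\Big(\|z(t_1)\|_{\mathcal H}^2+\int_{t_1}^\infty D_\rho[z]\,dt+L^{-\theta}\Big).$$
The sum over these $L$ is the tail of a convergent series.

Now sum over all $L$ and use (6.1). Let $t_0\to\infty$, then $K\to\infty$, then $R\to\infty$. $\Box$

The proof of Proposition 6.2 needs two lemmas. Fix a limit solution $v$.

**Lemma 6.3.** *There is an $x_2\le-3$ such that $v_t=0$ for $x\le x_2+1$.*

*Proof.* Fix $s$ and let $z=v(\cdot+s)-v$. By (4.5), the energy and the squared $L^2$ norm of $z(t)$ in $x\le-h$ are $O(e^{-h/32})$, uniformly in $t$.

Let $h\ge|x_1|$ be large. Let $\zeta=1$ for $x\le-h-1$ and $\zeta=0$ for $x\ge-h$. Given $\tau_0\ge1$ and a small $\epsilon$, choose a smooth $\tau(x)\ge1/128$ such that
$$\tau=1/128\text{ near }-\infty,\qquad\tau=\tau_0\text{ for }x\ge-h-2,\qquad|(\tau^2+\tau')'|\le\epsilon.$$
Put $\Phi(x)=\int_x^{-h-1}\tau$ and $y=e^\Phi\zeta z$. Then $y$ decays exponentially as $x\to-\infty$, and
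$$Py-2\tau y_x-(\tau^2+\tau')y=G:=e^\Phi P(\zeta z).$$

Let $\|\cdot\|$ be the space-time $L^2$ norm with weight $\operatorname{sech}\epsilon t$. Multiply the equation by $-\bar y_x\operatorname{sech}\epsilon t$ and by $-\bar y\operatorname{sech}\epsilon t$. Using (2.2), we obtain
$$\tfrac1{64}\|H^{1/2}y\|^2\le\big(\|G\|+\epsilon\|y_t\|\big)\|y_x\|+\epsilon\|y\|^2,$$
$$\|y_t\|^2+\|\tau y\|^2\le\|H^{1/2}y\|^2+\epsilon^2\|y\|^2+\|G\|\|y\|.$$
For $\epsilon$ a small absolute constant, it follows that $\|H^{1/2}y\|+\|y\|\le C\|G\|$, with $C$ independent of $h$ and $\tau_0$.

By Lemma 2.1(i) and (4.5), at each time
$$\|W|v|^2y\|_2\le\|W^{1/3}v\|^2_{L^6(x\le-h)}\|W^{1/3}y\|_6\le Ce^{-h/96}\|y\|_{\mathcal E},$$
and likewise for $v(\cdot+s)$. So the term $e^\Phi\zeta Pz$ in $G$ is absorbed once $h$ is large, independently of $s$. The commutator with $\zeta$ is supported where $\Phi\le0$. Hence $\|y\|$ is bounded as $\tau_0\to\infty$. Since $\Phi\ge\tau_0$ for $x\le-h-2$, $z$ vanishes there. $\Box$

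Let $J_1=[x_2,2]$, and $J_R=[R,2R]$ for dyadic $R\ge2$. For a small $\nu\in(0,\frac1{12}]$ define
$$\|z\|_X=\sup_{t,R}R^\nu\|z/r\|_{L^3([t,t+R];L^6(J_R))},\qquad\|f\|_Y=\sup_{t,R}R^{3\nu}\|f\|_{L^1([t,t+R];L^2(J_R))}.$$
By (4.5), $v$ satisfies $\alpha(t,R)\le CR^{-1/4}$. By Proposition 5.2 we can therefore fix $\nu$ so that $\|v\|_X<\infty$. Both norms are invariant under time translation, and Hölder's inequality gives
$$\|Wz_1\bar z_2z_3\|_Y\le C\|z_1\|_X\|z_2\|_X\|z_3\|_X. \tag{6.3}$$
Let $S_N$ be a smooth cutoff to time frequencies $|\lambda|\le2N$, equal to 1 for $|\lambda|\le N$. Put $\Delta_N=S_N-S_{N/2}$.

**Lemma 6.4.** *There are $N_0$ and $C$ such that, for all $N\ge N_0$ and $k\ge0$, the function $z=\Delta_N\partial_t^kv$ satisfies $\|z\|_X\le CN^{-\theta}\|Pz\|_Y$.*

*Proof.* Put $f=Pz$. Both $z$ and $f$ vanish for $x\le x_2+1$. Since $z$ is the convolution of $v$ with a Schwartz function of $t$, we have $\|f\|_Y<\infty$. For the same reason $z$ obeys the first bound in (4.5), with a constant $C_{N,k}$. By the frequency localization,
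$$\iint b|z|^2\le CN^{-2}\iint b|z_t|^2\qquad\text{whenever }0\le b(t+s,x)\le2(1+s^2)b(t,x). \tag{6.4}$$

Let $m_R^2=\sup_t\int_{J_R}e_0[z]$, and let $\tilde J_R$ be the $R/4$-neighbourhood of $J_R$. The local energy inequality gives
$$m_R^2\le C\sup_tR^{-1}\int_t^{t+R}\!\!\int_{\tilde J_R}e_0[z]\,ds+CR^{-6\nu}\|f\|_Y^2. \tag{6.5}$$

*Step 1: finiteness.* For large $R$, apply (2.4) with $b=(1+(t-t_0)^2/R^2)^{-1}\zeta(x/R)$, where $0\le\zeta\in C_c^\infty(0,\infty)$. The mass term is absorbed by (6.4), so $\iint b\,e_0[z]\le C_{N,k}R^{1/2}$. By (6.5), $m_R\le C_{N,k}R^{-3\nu}$. Thus $Z=\sup_RR^\nu m_R$ is finite. The same bound makes the integrals in Step 2 converge and the boundary terms at $t=\pm\infty$ vanish.

*Step 2: a weighted dilation estimate.* Let $\tilde r(x)\approx r$ be smooth and nondecreasing, constant for $x\le0$ and equal to $r$ for large $x$. Set
$$\eta=\big(1+\epsilon^2(t-t_0)^2/\tilde r^2\big)^{-1},\qquad a=(r^{2\nu}-3^{2\nu})\eta,\qquad\mu=r^{2\nu-1}\eta,\qquad d=1-3/r.$$
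For $x\ge x_2$, uniformly in $\epsilon\le1$,
$$a_x\ge c\mu,\qquad-aW'\ge c\mu d^2W,\qquad|a_t|\le C\epsilon|d|\mu,\qquad|aV'|+|a_{xxx}|+|a_{xtt}|\le C\mu.$$
Integrate (4.1) over all $t$, integrating the term with $a_{xt}$ by parts once more. Add a small multiple of (2.4) with $b=\mu d^2$, and fix $\epsilon$ small. This gives
$$\iint\mu\big(|z_x|^2+d^2e_0[z]\big)\le C\iint\mu|z|^2+C\iint r\mu|f|\,e_0[z]^{1/2}.$$
Poincaré's inequality near $x=0$ and (6.4) show that, for any $\delta>0$,
$$\iint\mu|z|^2\le\delta\iint\mu|z_x|^2+C_\delta N^{-2}\iint\mu d^2|z_t|^2.$$
So this term is absorbed if $N_0$ is large. The shell $J_R$ contributes at most $CR^{-2\nu}\|f\|_YZ$ to the source term. Hence
$$\mathcal M:=\sup_{t_0}\iint\mu\big(|z_x|^2+d^2e_0[z]\big)\le C\|f\|_YZ. \tag{6.6}$$

*Step 3: the photon sphere.* Let $\zeta_0\in C_c^\infty(-1,1)$ equal 1 near $x=0$. Put $g=P(\zeta_0z)$ and $\Gamma=\|f\|_Y+\mathcal M^{1/2}$. Then $\|g\|_{L^1L^2}\le C\Gamma$ on unit time intervals. Define
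$$y_1(t)=\int_0^1\zeta_0(s)\frac{\sin s\sqrt H}{\sqrt H}\,g(t-s)\,ds,\qquad y=\zeta_0z-y_1.$$
We have $\|y_1(t)\|_{\mathcal H}+\|Py(t)\|_2\le C\Gamma$ for all $t$. The function $y$ is supported in $|x|\le2$ and has time frequencies $|\lambda|\approx N$.

Let $Z_0=\sup_t\|y\|_{\mathcal H}$ and $T\ge1$. Choose a Schwartz function $\zeta$ with $\zeta\ge1$ on $[-1,1]$ and with $\hat\zeta$ compactly supported. Apply Lemma 3.2 and Plancherel's theorem to $\zeta((t-t_0)/T)y$. We obtain
$$\frac1T\int_{|t-t_0|\le T}\|y\|^2_{\mathcal H}\,dt\le C(\Gamma+Z_0/T)^2\log^2N.$$
By the energy inequality, $Z_0\le C(\Gamma+Z_0/T)\log N+CT\Gamma$. Taking $T$ to be a large multiple of $\log N$ gives $\sup_t\|\zeta_0z\|_{\mathcal H}\le C\Gamma\log N$.

*Step 4: conclusion.* With (6.5), Step 3 yields $Z\le C\Gamma\log N$. By (6.6), $Z\le C\|f\|_Y\log^2N$. Frequency localization and interpolation between $L^2$ and $L^6$ give
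$$\|z/r\|_{L^\infty L^4(J_R)}\le CN^{-1/4}R^{-\nu}Z.$$
The lemma now follows from the second estimate in (5.1), applied to cutoffs of $z$ around each $J_R$. $\Box$

*Proof of Proposition 6.2.* By Lemma 6.4 and (6.3), the dyadic sums $b_N=\sum_{N'>N}\|\Delta_{N'}v\|_X$ are finite. The operator $\Delta_N$ annihilates $|S_{N/16}v|^2S_{N/16}v$, so $b_N\le CN^{-\theta}b_{N/16}$. Thus $b_N$ decays faster than any power of $N$, and $c_k=\|\partial_t^kv\|_X/k!$ is finite for every $k$.

Split $\partial_t^kv$ at frequency $N$. Bernstein's inequality, Lemma 6.4 and the Leibniz rule give, for $k\ge1$,
$$c_k\le CNc_{k-1}+CN^{-\theta}\sum_{k_1+k_2+k_3=k}c_{k_1}c_{k_2}c_{k_3}.$$
The polynomials $Q_n(s)=\sum_{k\le n}c_ks^k$ therefore satisfy, for $s\ge0$,
$$Q_n\le c_0+CNsQ_n+CN^{-\theta}Q_n^3.$$
Choose $N$ large and then $s_0$ small. By continuity in $s$, $Q_n\le2c_0$ on $[0,s_0]$ for all $n$. Hence $v$ extends holomorphically to a strip around the real $t$-axis, with values in $L^6_{loc}$.

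Let $v^*(t)=\overline{v(\bar t)}$. The equation $Pv+Wv^2v^*=0$ holds in the strip, so $v$ takes values in $H^2_{loc}\subset C^0$. For fixed real $t$, the pair $(v,v^*)(t+is)$ is a locally bounded solution of a semilinear elliptic system in $(s,x,\omega)$, with principal part $-\partial_s^2+H$. The coefficients and the nonlinearity are analytic. Such solutions are smooth, hence real analytic [Mo].

By Lemma 6.3 the pair is independent of $s$ on an open set, and therefore everywhere. So $v_t=0$. Testing the equation with $\bar v$ gives $\|v\|^2_{\mathcal E}+\int W|v|^4=0$. $\Box$

## 7. Scattering theory

We state the results for $t\to+\infty$. Those for $t\to-\infty$ follow by time reversal.

**Theorem 7.1.** *Let $m>0$. No symmetry is assumed.*

*(i) (Asymptotic states.) For every solution $\psi$ there is exactly one linear solution $\phi_+$ such that $w=\psi-\phi_+$ satisfies*
$$\lim_{t\to\infty}\Big(\int_{x\le R}e_0[w]+\int_{x\ge\delta t}e_0[w]\Big)=0\qquad\text{for all }R,\delta>0. \tag{7.1}$$
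*Moreover,*
$$\lim_{T\to\infty}\frac1T\int_0^T\!\!\int\big(|w_x|^2+W|\nabla_\omega w|^2\big)dt=0, \tag{7.2}$$
$$\lim_{t\to\infty}\|w(t)\|^2_{\mathcal H}=2E(\psi)-\|\phi_+\|^2_{\mathcal H}. \tag{7.3}$$

*(ii) (Existence of wave operators.) For every linear solution $\phi_+$ there is at least one solution $\psi$ such that*
$$\|\psi(t)-\phi_+(t)\|_{\mathcal H}\to0\qquad\text{as }t\to\infty. \tag{7.4}$$

**Theorem 7.2.** *(Asymptotic completeness.) Every radial solution satisfies (7.4). The map $\Omega_+$ that sends the Cauchy data of $\psi$ to those of $\phi_+$ is a homeomorphism of the radial subspace of $\mathcal H$ onto itself.*

*Proof of Theorem 7.1.* Put $f=-W|\psi|^2\psi$.

*Step 1: the weak limit.* By Hölder's inequality, $\int rF^{-1/8}|f|\le C$. For $\phi\in\mathcal D$, (3.1) then gives
$$\Big|\frac d{dt}\langle\psi,\phi\rangle_{\mathcal H}\Big|\le C\|r^{-1}F^{1/8}\phi_t\|_\infty\le C_\phi t^{-5/4}, \tag{7.5}$$
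uniformly over solutions of bounded energy. So there is a linear solution $\phi_+$ such that $w=\psi-\phi_+$ satisfies $\langle w(t),\phi(t)\rangle_{\mathcal H}\to0$ for every linear solution $\phi$. Together with Proposition 6.1, this gives (7.3).

If two linear solutions both satisfy (7.1), their difference is orthogonal to $\mathcal D$ by (3.1). This proves uniqueness.

*Step 2: two observables.* Let $\rho$ be admissible on $[T,\infty)$, with $\int_T^\infty\gamma_\rho\,dt\le1$. Consider the bounded bilinear forms
$$\Theta_1(w,\phi)=\int\beta\,e_0(w,\phi),\qquad\Theta_2(w,\phi)=\operatorname{Re}\int\big(\bar w_tA\phi+\bar\phi_tAw\big),$$
where $e_0(\cdot,\cdot)$ is the polarized energy density. Let $\phi$ be a linear solution. Polarizing (2.3) and (4.1) gives
$$\Big|\frac d{dt}\Theta_j(w,\phi)\Big|\le CD_\rho[w]^{1/2}D_\rho[\phi]^{1/2}+|N_j|,\qquad N_1=\int\beta\bar f\phi_t,\quad N_2=\int\bar fA\phi.$$
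By (4.2), $\int_T^\infty D_\rho[\phi]\,dt\le C\|\phi\|^2_{\mathcal H}$.

The same inequality holds with a second linear solution $\phi'$ in place of $w$, and without $N_j$. So the functionals $\phi'\mapsto\Theta_j(\phi',\phi)(t)$ converge in norm as $t\to\infty$. By Step 1, $\Theta_j(w,\phi)(t)\to0$. Hence, for $\|\phi\|_{\mathcal H}\le1$,
$$|\Theta_j(w,\phi)(T)|\le C\Big(\int_T^\infty D_\rho[w]\,dt\Big)^{1/2}+\int_T^\infty|N_j|\,dt. \tag{7.6}$$
We shall estimate the first term by applying (4.3) to $\psi$ and to $\phi_+$.

*Step 3: the horizon.* Take $\rho=(R^{3/2}+t-T)^{2/3}$. By (4.3) and Lemma 2.1(iii), the right side of (7.6) with $j=1$ is at most $o(1)+CR^{-1/4}$ as $T\to\infty$. Choosing the data of $\phi$ at time $T$ proportional to those of $w$, we obtain
$$\int_{x\le-16\log R}e_0[w](T)\le o(1)+CR^{-1/4}.$$
The local energies of $\psi$ and $\phi_+$ tend to zero, and $R$ is arbitrary. So the first integral in (7.1) tends to zero.

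*Step 4: the gradient at infinity.* Fix $s\in(0,\frac18)$ so small that $(3,p_1)\in\mathcal N$, where $\frac1{p_1}=\frac16+\frac s4$. For small $\delta$ take
$$\rho=\delta T\,(t/T)^{1/(1+s/4)}.$$
Then $\int_T^\infty\gamma_\rho\,dt\le o(1)+C\delta$, and by (4.3) the same bound holds for $\int_T^\infty D_\rho[w]\,dt$.

Let $\phi(T)=0$ and $\phi_t(T)=g$, where $g$ is supported in $[0,2T]$ and $\|g\|_2\le1$. The operator $\Lambda=(1-\Delta_{S^2})^{1/2}$ commutes with $H$, and $H\ge cW\Lambda^2$. Therefore
$$\|\Lambda\phi(t)\|_2\le\|\Lambda H^{-1/2}g\|_2\le C\|W^{-1/2}g\|_2\le CT.$$
Let $\phi_R$ be a cutoff of $\phi$ to $x\approx R$. By Lemma 2.1(ii), $\|\phi_R/r\|_{L^4}\le C(T/R)^{1/2}$. Interpolating with the $H^1$ bound gives
$$\|\phi_R/r\|_{W^{1-s,p'}}\le C(T/R)^{s/2},\qquad\tfrac1p=\tfrac12+\tfrac s4,\quad\tfrac1p+\tfrac1{p'}=1.$$

Split $N_2$ by a partition of unity subordinate to the intervals $(6R,15R)$, with $R$ dyadic. For each $R$, split time into the intervals $I_n=[T+nR,T+(n+1)R]$, $n\ge0$. On each piece we may replace $\psi/r$ by the function $\tilde u=\tilde\psi/r$ of Proposition 5.2. By duality and the fractional Leibniz rule, the piece contributes to $\int|N_2|\,dt$ at most
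$$C\big\||\tilde u|^2\tilde u\big\|_{L^1W^{s,p}}(T/R)^{s/2}\le C\|\tilde u\|^2_{L^3L^6}\|\tilde u\|_{L^3W^{s,p_1}}(T/R)^{s/2}=o(1)\,(T/R)^{s/2}.$$
By (4.4), the $o(1)$ is uniform over the pieces with $R\ge\delta T/15$.

A piece meets the support of $a$ only if $\rho(T+nR)\le15R$. This forces $R\ge\delta T/15$, and leaves at most $C_\delta(R/T)^{s/4}$ values of $n$. Summing over $R$, we get $\int_T^\infty|N_2|\,dt=o(1)$.

Now (7.6) gives $\|Aw(T)\|_{L^2([0,2T])}\le o(1)+C\delta^{1/2}$. We have $Aw=w_x$ for $x\ge2\delta T$, and $\delta$ can be taken arbitrarily small. The energy in $x\ge2t$ tends to zero by finite speed of propagation. Hence
$$\|w_x(t)\|_{L^2(x\ge\delta t)}\to0\qquad\text{for every }\delta>0. \tag{7.7}$$

*Step 5: the energy at infinity.* Let $0\le\zeta\in C_c^\infty(\delta/2,3)$ equal 1 on $[\delta,2]$. Apply (2.3) to $w$ with $b=\zeta(x/T)$, on the interval $\delta T/4\le t\le T$. At the initial time $b$ is supported in $x\ge2t$, so the initial term is $o(1)$. The flux term is $o(1)$ by (7.7). The source term is $o(1)$ by (4.4) and a bounded number of applications of Proposition 5.2. This completes the proof of (7.1).

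Next, (4.2) with constant $\rho\approx R$ gives
$$\int_0^T\!\!\int_{[R,2R]}\big(|w_x|^2+\sigma[w]\big)dt\le C(R+T/R).$$
The sum over dyadic $R\in[R_1,\delta T]$ is at most $CT(\delta+1/R_1)$. With (7.1), this proves (7.2).

*Step 6: proof of (ii).* Let $\psi_n$ be the solution with the Cauchy data of $\phi_+$ at time $n$. Then $2E(\psi_n)\to\|\phi_+\|^2_{\mathcal H}$. A subsequence converges weakly to a solution $\psi$ with $2E(\psi)\le\|\phi_+\|^2_{\mathcal H}$.

By (7.5), $\langle\psi_n(t)-\phi_+(t),\phi(t)\rangle_{\mathcal H}=O(t^{-1/4})$ for $\phi\in\mathcal D$, uniformly in $n\ge t$. So $\phi_+$ is the asymptotic state of $\psi$, and (7.3) gives (7.4). $\Box$

*Proof of Theorem 7.2.* Let $\psi$ be radial. The map $\psi\mapsto W^{1/5}\psi$ is compact from $\mathcal E$ to $L^2$. By Proposition 6.2,
$$\epsilon_T=\sup_{t\ge T}\|W^{1/5}\psi(t)\|_2\to0.$$
Let $S(t)=\|W^{2/5}\psi\|_{L^2([T,t];L^\infty)}$. Then $\|f\|_{L^1([T,t];L^2)}\le\epsilon_TS(t)^2$. Lemma 3.1 and Duhamel's formula give
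$$S(t)\le C+C\epsilon_TS(t)^2.$$
For large $T$, continuity in $t$ shows that $S$ is bounded. So $f\in L^1([T,\infty);L^2)$, and (7.4) follows.

The construction in Step 6 preserves radial symmetry, so $\Omega_+$ is onto. Suppose that two radial solutions $\psi_1,\psi_2$ have the same asymptotic state. Duhamel's formula from $t=\infty$ gives
$$\sup_{t\ge T}\|\psi_1-\psi_2\|_{\mathcal H}\le C\sum_{j=1,2}\|W^{2/5}\psi_j\|^2_{L^2([T,\infty);L^\infty)}\,\sup_{t\ge T}\|\psi_1-\psi_2\|_{\mathcal H}.$$
Taking $T$ large shows that $\psi_1=\psi_2$.

By (7.5), $\Omega_+$ is weakly sequentially continuous. By (7.3), $\|\Omega_+\psi\|_{\mathcal H}^2=2E(\psi)$. These two facts make $\Omega_+$ continuous in norm.

Conversely, suppose that $\Omega_+\psi_n\to\Omega_+\psi$. Then $E(\psi_n)\to E(\psi)$, and $\psi_n\rightharpoonup\psi$ by weak continuity and injectivity. Both terms of $E$ are weakly lower semicontinuous, so each converges. Hence $\psi_n\to\psi$ in $\mathcal H$. $\Box$

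In particular, the radial scattering operator $\Omega_+\Omega_-^{-1}$ is a norm-preserving homeomorphism of the whole radial energy space.

We finally return to equation (1.1). By the linear completeness theorem of [Ba], $\phi_+/r$ is asymptotic in energy to the sum of two waves. One is a function of $(t+x,\omega)$ that falls into the black hole. The other is a free Klein–Gordon wave at infinity, with Dollard's logarithmic phase correction. Theorem 7.2 gives exactly this description for every radial solution of (1.1). Theorem 7.1 gives it for every solution, outside the region $1\ll r\ll t$.
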